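\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ran}{\operatorname{ran}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{introdefinition}{Definition}

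\title{Continuity of Fuglede--Kadison Determinants for\\ Cubulated Hyperbolic Groups and Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
L\"uck asked whether the Fuglede--Kadison determinant of a matrix over a complex group ring depends continuously on its coefficients when the finite subgroups have bounded order. For free abelian groups this is Boyd's theorem on the continuity of Mahler measure. We give an affirmative answer for all cubulated hyperbolic groups and all fundamental groups of finite-volume hyperbolic 3-manifolds. More precisely, the spectral mass of the singular values below $\eps$ decays faster than every power of $1/|\log\eps|$, locally uniformly among injective matrices with a fixed support.

As an application, we prove that the twisted $L^2$-torsion of every compact orientable irreducible 3-manifold with infinite fundamental group and empty or incompressible toral boundary is continuous on the whole representation variety. The proof rests on a combination theorem for groups acting on trees with malnormal edge stabilizers.
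\end{abstract}

\noindent\textit{Keywords:} Fuglede--Kadison determinant, small singular values, hyperbolic groups, cube complexes, division rings, twisted $L^2$-torsion

\section{Introduction}

Let $G$ be a countable group, acting on $\ell^2(G)$ by the left regular representation. Let $\mathcal NG$ be its von Neumann algebra and $\Tr$ the unnormalized trace on $M_n(\mathcal NG)$. For a finite set $S\subset G$, we write $M_n(\C[S])$ for the finite-dimensional space of matrices over $\C G$ whose entries are supported in $S$.

\begin{introdefinition}
For $A\in M_n(\mathcal NG)$, let $\mu_{|A|}$ be the spectral measure of $|A|$ with respect to $\Tr$. The \emph{Fuglede--Kadison determinant} \cite{FK} of $A$ is
\[
\det A=\exp\int_{[0,\infty)}\log x\,d\mu_{|A|}(x).
\]
In particular, $\det A=0$ if $A$ is not injective.
\end{introdefinition}

For $G=\Z^r$ this is the Mahler measure of the ordinary determinant of $A$. For amenable groups it computes the entropy of principal algebraic actions \cite{LiThom}, and in topology it is the basic ingredient of $L^2$-torsion \cite{LueckBook}. In many applications $A$ varies in a family, such as an operator pencil or a boundary operator twisted by a varying representation. One then needs to know how the determinant varies.

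The measure $\mu_{|A|}$ depends continuously on $A$, so the determinant is upper semicontinuous. Anything more requires control of the small singular values. Li and Thom asked whether injective matrices over complex group rings of amenable groups have positive determinant \cite[Question~3.13]{LiThom}. Wang, Wang and Yang \cite{WWY} proved this for extensions of torsion-free abelian groups by $\Z$, and disproved it for lamplighter groups. Their formulas exhibit a pencil whose determinant vanishes on a dense subset of an interval and is positive almost everywhere on it. The counterexamples use finite subgroups of unbounded order. In the absence of such subgroups, L\"uck asked for a property stronger than positivity \cite[Question~9.11]{LueckTwist}; see also \cite[Question~6.7]{LueckSurvey}.

\medskip
\noindent\textbf{Continuity question.}
Suppose that the finite subgroups of $G$ have bounded order. Is $\det$ continuous on $M_n(\C[S])$ for all $n$ and $S$?
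\medskip

For $\Z^r$ the answer is affirmative by a theorem of Boyd \cite{Boyd}, and the virtually abelian case follows \cite[Corollary~2.7]{DFL}. As far as we know, only special families have been treated over other groups. Liu \cite{Liu} proved continuity under twisting by a real character. Mai and Speicher \cite{MS} computed the determinants of linear pencils in semicircular variables. The small singular values can behave badly even without torsion. For example, they prevent approximation of determinants by finite quotients in the Heisenberg group \cite{Kammeyer}.

Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Our first result answers the continuity question for a large class of groups.

\begin{theorem}\label{main1}
Let $G$ be a cubulated hyperbolic group or the fundamental group of a finite-volume hyperbolic 3-manifold. Then
\[
\det:M_n(\C[S])\longrightarrow[0,\infty)
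\]
is continuous for every $n\ge1$ and every finite $S\subset G$.
\end{theorem}

The theorem covers free groups, hyperbolic surface groups, finitely presented $C'(1/6)$ groups and one-relator groups with torsion; see \cite{Wise}. Its conclusion passes to arbitrary subgroups. We deduce it from a uniform estimate.

\begin{theorem}\label{main2}
Let $G$ be as in Theorem~\ref{main1}, and let $\mathcal K\subset M_n(\C[S])$ be a compact set of injective matrices. For every $\kappa>0$ there is a constant $C$ such that
\[
\mu_{|A|}([0,\eps])\le \frac{C}{|\log\eps|^{\kappa}},\qquad A\in\mathcal K,\quad 0<\eps\le\tfrac12 .
\]
\end{theorem}

Positivity and continuity of the determinant need only some $\kappa>1$. The full estimate depends on negative curvature: lattices in Sol have group ring elements with spectral mass of order $|\log\eps|^{-2}$ \cite{KV}.

We next consider 3-manifolds. Twisting the $L^2$-chain complex of $M$ by a representation $\rho:\pi_1M\to\mathrm{SL}_n(\C)$ gives the twisted $L^2$-torsion $\tau^{(2)}(M,\rho)$ \cite{LueckTwist}. B\'enard and Raimbault \cite{BR} proved that it is analytic near the holonomy of a hyperbolic structure. Duan \cite{Duan} proved that it is positive everywhere and continuous on the upper triangular representations, and left its continuity in general open.

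\begin{theorem}\label{main3}
Let $M$ be a compact orientable irreducible 3-manifold with infinite fundamental group and empty or incompressible toral boundary. For every $n$, the function $\rho\mapsto\tau^{(2)}(M,\rho)$ is continuous on $\operatorname{Hom}(\pi_1M,\mathrm{SL}_n(\C))$.
\end{theorem}

The proof of Theorem~\ref{main2} cuts the group along hyperplanes. An equation $Ax=0$ becomes a linear system on the dual tree, and too many small singular values give a space of very accurate approximate solutions. Restricting these solutions to the edges produces a nested family of subspaces, indexed by the accuracy. We show that in a minimal system these subspaces have small dimension, and that small subspaces must grow very rapidly as the accuracy increases. This bounds the dimension of the space of approximate solutions. Both steps use the malnormal special quotient theorem, which reduces them to one statement about free products.

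Several ideas come from earlier work. Lemma~\ref{flow} is a quantitative relative of Linnell's argument on trees \cite{Linnell} and of the pairing of kernels with cokernels in free probability \cite{CS,MSY}. Linearization of rational expressions is standard in the theory of skew fields \cite{Cohn}. The comparison of ranks with leading coefficients follows the approach of Hughes \cite{Hughes} and Jaikin-Zapirain--L\'opez-\'Alvarez \cite{JL}. The rings of Subsection~\ref{ss:seq} are modelled on those of Robinson and Colombeau.

Section~\ref{s2} introduces these rings and the expansion of their rational elements. Section~\ref{s3} proves the combination theorem. Section~\ref{s4} applies it to the groups above and proves the three main theorems.

\section{Preliminaries}\label{s2}

In Sections~\ref{s2} and \ref{s3}, the group $G$, and hence every subgroup considered, is countable and residually torsion-free nilpotent.

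\subsection{Two rings of sequences}\label{ss:seq}

Let $\cU G$ be the algebra of operators affiliated with $\mathcal NG$. For a matrix $x$ over $\cU G$, put
\[
\Phi(x;\lambda)=\Tr\chi_{(\lambda,\infty)}(|x|).
\]
This does not change when $G$ is enlarged. We have $\Phi(x^*;\lambda)=\Phi(x;\lambda)$, and by \cite{FackKosaki},
\begin{equation}\label{eq:Phi}
\max\{\Phi(x+y;\lambda+\lambda'),\ \Phi(xy;\lambda\lambda')\}\le\Phi(x;\lambda)+\Phi(y;\lambda').
\end{equation}

Fix a free ultrafilter $\omega$ on $\mathbb N$ and a sequence $\Lambda$ of positive numbers tending to infinity. Until the end of Section~\ref{s3}, a scalar, matrix or projection means a sequence of such objects, of fixed size. Relations are required to hold on a set in $\omega$, and $\lim$ is the limit along $\omega$. The letters $s,\gamma,\theta,\kappa$ denote fixed positive real numbers. Put
\[
\eps_s=\exp(-\Lambda^s).
\]
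If $s'>s$, then $\eps_{s'}$ is smaller than every fixed power of $\eps_s$. A number $m\ge0$ is \emph{negligible} if $m\le\Lambda^{-\kappa}$ for every $\kappa$.

\begin{definition}
A matrix $x$ over $\cU G$ is \emph{moderate} if $\Phi(x;\eps_s^{-1})$ is negligible for every $s$, and \emph{weakly moderate} if $\lim\Phi(x;\eps_s^{-1})=0$ for every $s$. It is \emph{null} if $\Phi(x;\eps_s)$ is negligible for some $s$. Its \emph{rank} is
\[
\rk x=\inf_{s>0}\ \lim\Phi(x;\eps_s).
\]
Let $\cQ(G)$ be the ring of moderate elements modulo null elements. Let $\cR(G)$ be the ring of weakly moderate elements modulo elements of rank zero.
\end{definition}

These are $*$-rings by \eqref{eq:Phi}, and there is a natural map $\cQ(G)\to\cR(G)$. A projection vanishes in $\cQ(G)$ when its trace is negligible, and in $\cR(G)$ when its trace tends to zero. If $\Tr x^*x\le C\eps_s$, then $x$ is null.

The ring $\cR(G)$ is von Neumann regular. Indeed, given a matrix $x$, a diagonal argument gives a number $\lambda$, larger than every $\eps_s$, with $\lim\Phi(x;\lambda)=\rk x$. Discarding the singular values $\le\lambda$ does not change the class of $x$, and what remains has a partial inverse of norm at most $\lambda^{-1}$. This also shows that the range of $x$ is the range of a projection $P$ with $\lim\Tr P=\rk x$.

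We call finitely generated right submodules of $\cR(G)^n$ \emph{subspaces}, and often use the same letter for a projection and its range. By regularity, sums, intersections, kernels and orthogonal complements are subspaces. The rank gives a faithful dimension satisfying the usual dimension formulas. A subspace is \emph{defined over} $H\le G$ if it is the range of a matrix over $\cR(H)$.

\begin{lemma}\label{approx}
Let $a$ be a uniformly bounded matrix. If $a\xi=0$ over $\cQ(G)$, there are $s$ and a projection $p$ with $\|ap\|\le\eps_s$ and $p\xi=\xi$ over $\cQ(G)$. If $a\xi=0$ over $\cR(G)$, then for every $\theta$ there are $s$ and $p$ with $\|ap\|\le\eps_s$ and $\rk(\xi-p\xi)\le\theta$.
\end{lemma}

\begin{proof}
Choose $s$ so that $\Phi(a\xi;\eps_{2s})$ is negligible, respectively at most $\theta$. Let $e$ be the meet of $\chi_{(\eps_s,\infty)}(|\xi|)$ and $\chi_{[0,\eps_{2s}]}(|a\xi|)$, and let $p$ be the range projection of $\xi e$. Then $\|ap\|\le\eps_{2s}/\eps_s\le\eps_s$ and $\Phi(\xi-p\xi;\eps_s)\le\Phi(a\xi;\eps_{2s})$.
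\end{proof}

\begin{lemma}\label{toeplitz}
Let $C'\lhd C\le G$, with $C/C'$ infinite cyclic and generated by the image of $t$. Let $b=\sum_{j=0}^Db_jt^j$, where the $b_j$ are moderate matrices over $\cU C'$. For all $s$ and $\theta$ there is a negligible $m$ such that
\[
\Phi(b;\eps_{2s})\ge(1-\theta)\,\Phi(b_0;\eps_s)-m .
\]
If the $b_j$ are only weakly moderate, this holds with $\lim m=0$, and hence $\rk b\ge\rk b_0$.
\end{lemma}

\begin{proof}
For $|z|=1$, the matrix $\sum z^jb_jt^j$ is the image of $b$ under a trace-preserving automorphism. Let $L$ be the lower triangular $r\times r$ block Toeplitz matrix with $b_jt^j$ on its $j$th subdiagonal. It is a corner of a block circulant of size $r+D$. Diagonalizing the circulant gives $\Phi(L;\lambda)\le(r+D)\Phi(b;\lambda)$.

Let $e=\chi_{(\eps_s,\infty)}(|b_0|)$, and choose $c=ec$ with $cb_0=e$ and $\|c\|\le\eps_s^{-1}$. Then $c^{\oplus r}Le^{\oplus r}$ is $e^{\oplus r}$ plus a strictly triangular matrix. Inverting it by a finite geometric series gives $Y$ with $YLe^{\oplus r}=e^{\oplus r}$. By \eqref{eq:Phi}, the number $m=\Phi(Y;\frac12\eps_{2s}^{-1})$ is negligible, respectively has limit zero, and $r\Tr e\le m+\Phi(L;\eps_{2s})$. Now take $r$ large.
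\end{proof}

\subsection{Division rings and leading terms}

The moderate real scalars form a convex subring of the real closed field $\R^\omega$. A maximal subfield $k_0\supset\R$ of such a ring maps isomorphically onto its residue field. Put $k=k_0(i)$. Every moderate scalar is then the sum of an element of $k$ and a null scalar.

The group $G$ is locally indicable. Hence it satisfies the strong Atiyah conjecture \cite{JL}: the division closure of $\C G$ in $\cU G$ is a division ring, and kernels of matrices over $\C G$ have integer dimension. Let $\cD(G)$ be the division ring generated by $kG$ in the ultrapower of this division closure. It is closed under adjoints. So the orthogonal projection onto a subspace of $\cD(G)^n$ has entries in $\cD(G)$.

\begin{definition}
The group $G$ is \emph{tame} if every element of $\cD(G)$ is moderate, for all choices of $\omega$, $\Lambda$ and $k$.
\end{definition}

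A group is tame if and only if all its finitely generated subgroups are. Torsion-free abelian groups are tame. Indeed, if a Laurent polynomial $f$ with given support has largest coefficient of modulus one, then $\{|f|\le\delta\}$ has measure at most $C\delta^c$ in the torus, where $C,c>0$ depend only on the support.

Suppose that $G$ is finitely generated, $N\lhd G$, and $G/N$ is residually torsion-free nilpotent. Refining the rational lower central series gives a finite or infinite chain
\[
G=C_0>C_1>\cdots,\qquad \bigcap_jC_j=N,
\]
with infinite cyclic central factors. It defines a lexicographic bi-order on $G/N$. Hughes' theorem says that a crossed product of a division ring with a locally indicable group has at most one Hughes-free division ring of fractions \cite{Hughes}. For $\cD(N)*G/N$, the ring $\cD(G)$ is Hughes-free, because coset representatives of any subgroup $H$ are linearly independent over $\cU H$. The division closure in the Malcev--Neumann ring is Hughes-free too. Thus elements of $\cD(G)$ expand as series
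\[
\sum_{gN\in G/N}x_g\,g,\qquad x_g\in\cD(N),
\]
with well-ordered support. The \emph{leading coset} and \emph{leading term} of a nonzero matrix refer to the least coset occurring in its entries. If $gN$ is the leading coset, then for large $j$ it is the only coset of the support in $gC_j$. This holds as soon as $gC_j$, which is convex, misses the second coset of the support.

\begin{lemma}\label{weak}
Every element of $\cD(G)$ is weakly moderate. Hence $\cD(G)\subset\cR(G)$.
\end{lemma}

\begin{proof}
We may assume that $G$ is finitely generated, and we take $N=1$. For $C\le G$, let $\mathcal E_0(C)=kC$, and let $\mathcal E_{h+1}(C)$ be the ring generated by $\mathcal E_h(C)$ and the inverses of its nonzero elements.

Let $t$ generate $C_j/C_{j+1}$. We claim that every $x\in\mathcal E_h(C_j)$ has the form $t^l\alpha(1-tM)^{-1}\beta$, with matrices $\alpha,M,\beta$ over $\mathcal E_h(C_{j+1})$. Such expressions are closed under sums and products. If $x\neq0$ has this form, extracting powers of $t$ gives
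\[
x=t^{l'}\bigl(c+t\alpha'(1-tM)^{-1}\beta\bigr),
\]
where $0\neq c\in\mathcal E_h(C_{j+1})$ is the lowest Laurent coefficient. The bracket is a Schur complement in
\[
L=\begin{pmatrix}1-tM&\beta\\-t\alpha'&c\end{pmatrix}.
\]
The constant term of $L$ is invertible over $\mathcal E_{h+1}(C_{j+1})$, so $x^{-1}$ has the required form over that ring. The claim follows by induction on $h$.

Suppose now that $\mathcal E_h(G)$ consists of weakly moderate elements, as it does for $h=0$. Lemma~\ref{toeplitz}, applied to $L$, gives $\rk x\ge\rk c$. Repeatedly passing to the lowest coefficient leads to a nonzero scalar multiple of a group element. Thus every nonzero $x\in\mathcal E_h(G)$ has rank one. This means that $x^{-1}$ is weakly moderate.
\end{proof}

We identify a subspace of $\cD(G)^n$ with its span over $\cR(G)$. If $x$ is a matrix with $n$ rows over a ring containing a division ring $D$, its \emph{$D$-hull} is the subspace of $D^n$ cut out by the rows $b$ over $D$ with $bx=0$. It is the smallest $D$-subspace whose span contains the columns of $x$.

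A moderate matrix $J$ is \emph{almost injective} on a projection $U$ if for all $s,\theta$ there is a negligible $m$ with
\[
\Phi(JU;\eps_s)\ge(1-\theta)\Tr U-m .
\]

\begin{lemma}\label{lead}
Let $G$ and $N$ be as above. Let $J$ be a matrix over $\cD(G)$ with leading coset $N$ and leading term $J_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $U,U'$ are subspaces defined over $N$ and $JU'\subset U$, then $J_0U'\subset U$.
\item Suppose that $J$ has entries in $\cD(H)$ for a tame subgroup $H$. If $J_0$ is almost injective on a projection $U$ over $\mathcal NN$, then so is $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J^{(j)}$ be the part of $J$ supported in $C_j$. Then $J^{(0)}=J$, and $J^{(j)}=J_0$ for large $j$. The ring $\cD(C_j)$ is the Ore division ring of fractions of a skew polynomial ring $\cD(C_{j+1})[t]$. Inductively, $J^{(j)}$ is a matrix over $\cD(C_j)$, and it is a power series in $t$ with constant term $J^{(j+1)}$. So $aJ^{(j)}=b$, where $a$ is a polynomial with constant term $1$, and $b$ is a matrix polynomial with constant term $J^{(j+1)}$.

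For (i), apply Lemma~\ref{toeplitz} to $\left(\begin{smallmatrix}aI&bU'\\1-U&0\end{smallmatrix}\right)$ and take Schur complements. This gives
\[
\rk (1-U)J^{(j)}U'\ge\rk(1-U)J^{(j+1)}U' .
\]
For (ii), choose $a$ and $b$ using the chain $H\cap C_j$. Their coefficients are then moderate. If $J^{(j+1)}$ is almost injective on $U$, Lemma~\ref{toeplitz} applied to $bU$ shows that $b$ is too. By \eqref{eq:Phi}, so is $J^{(j)}$.
\end{proof}

\section{Linear systems on trees and a combination theorem}\label{s3}

\subsection{Local operators and a conservation law}

Let $G$ act on a tree $T$, preserving the bipartition of its vertices into types $1$ and $2$. A \emph{labelling} assigns an edge $e_j$ to each coordinate $j$ of $\ell^2(G)^n$. Place the basis vector $(j,g)$ on the edge $g^{-1}e_j$. Let $1_e$ project onto the span of the basis vectors placed on $e$, and put $1_v=\sum_{e\ni v}1_e$.

A matrix is \emph{edge-local} if it commutes with every $1_e$. It is \emph{$i$-local} if it commutes with $1_v$ for every vertex $v$ of type $i$. A subspace is local if it is the range of a local projection. The map
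\[
\mathbb E(x)=\sum_e1_e\,x\,1_e
\]
is the trace-preserving conditional expectation onto the edge-local matrices.

We may multiply the $j$th coordinate on the left by $g$ and replace $e_j$ by $ge_j$. After such a \emph{relabelling}, labels in the same orbit coincide. For a given $i$, we can also arrange that their endpoints of type $i$ coincide when they lie in the same orbit. Edge-local matrices are then block diagonal, with one block over $G_e$ for each label $e$. Likewise, $i$-local matrices have blocks over vertex stabilizers $G_v$. We say \emph{edge-rational} and \emph{$i$-rational} when the blocks are over $\cD(G_e)$ and $\cD(G_v)$, respectively.

\begin{lemma}\label{flow}
Let $Q_i$ be $i$-local projections and let $p,q\in M_n(\mathcal NG)$ be projections. If $\|(1-Q_i)p\|\le\delta$ and $\|Q_iq\|\le\delta$ for $i=1,2$, then
\[
\Tr(q\,\mathbb E(p))\le16n\delta^2 .
\]
\end{lemma}

\begin{proof}
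For unit vectors $x\in\ran p$ and $y\in\ran q$, put $f(e)=\langle1_ex,y\rangle$. Then $\sum_e|f(e)|\le1$. At a vertex $v$ of type $i$,
\[
\sum_{e\ni v}f(e)=\langle1_v(1-Q_i)x,1_vy\rangle+\langle1_vx,1_vQ_iy\rangle .
\]
By Cauchy--Schwarz, the absolute values of these vertex sums add up to at most $4\delta$. Fix $e$, and add the vertex sums over one component of $T\setminus e$, with opposite signs for the two types. Every edge other than $e$ cancels, so $|f(e)|\le4\delta$. Hence $\|q1_ep\|\le4\delta$ for all $e$. Equivalently, $\|\mathbb E(q)^{1/2}\mathbb E(p)^{1/2}\|\le4\delta$, which implies the assertion.
\end{proof}

\begin{lemma}\label{trivial}
Suppose that the edge stabilizers are trivial, and let $\cX$ be $\cQ$ or $\cR$. Let $Q_i$ be $i$-local projections, and suppose that $\xi=Q_1\xi=Q_2\xi$ over $\cX(G)$. Let $V$ be the smallest edge-local $k$-subspace whose span over $\cX(G)$ contains $\xi$. Then
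\[
V\subset\ran Q_1+\ran Q_2\qquad\text{over }\cR(G).
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a matrix over $\cR(G)$ whose range is $(\ran Q_1+\ran Q_2)^\perp$. Given $\theta$, apply Lemma~\ref{approx} to $\xi$ and to $\eta$. We obtain projections $p,q$ satisfying the hypotheses of Lemma~\ref{flow} with $\delta=\eps_s$. Put $V'=\chi_{(\eps_s,\infty)}(\mathbb E(p))$. Then $\Tr((1-V')p)\le n\eps_s$ and $\Tr(V'q)\le16n\eps_s$, so $(1-V')p$ and $V'q$ are null. Up to a null matrix, $V'$ is an edge-local projection over $k$. We have $\rk V'\eta\le\theta$. Also $(1-V')\xi$ is null if $\cX=\cQ$, and has rank at most $\theta$ if $\cX=\cR$.

In a finite-dimensional $k$-space of rows over $\cR(G)$, the nonzero ranks are bounded away from zero. Indeed, the span of the rows of rank at most $\theta$ stabilizes as $\theta\to0$, and the stable span consists of rows of rank zero. Apply this to the spans of the rows of $\eta$ and of $\xi$. For small $\theta$ we get $V'\eta=0$ over $\cR(G)$ and $V'\xi=\xi$ over $\cX(G)$. Thus $V\subset V'\subset\ran Q_1+\ran Q_2$.
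\end{proof}

\subsection{Free products}

The following statement will be used twice, once over each of our two rings.

\begin{proposition}\label{free}
Let $N=B_0*\cdots*B_r$. Let $\cX=\cR$, or let $\cX=\cQ$ and assume that $N$ is tame. Partition the coordinates into blocks $0,\dots,r$, and let $U=\bigoplus U_j$, where $U_j$ is a projection over $\mathcal NB_j$. Let $x=(x_j)$ be a matrix over $\cX(N)$ with $Ux=x$. Let $W$ be the $\cD(N)$-hull of $x$, and let $\widehat W\supset W$ be the direct sum of the $\cD(B_j)$-hulls of the $x_j$. Then
\[
\widehat W\subset W+U\qquad\text{over }\cR(N).
\]
\end{proposition}

\begin{proof}
The coefficients of a system of equations for $W$ are built from $k$ and the groups $B_j$ by sums, products and inverses. Introduce an auxiliary variable for each step, writing $z'=a^{-1}z$ as $z=az'$. Every equation is then either $k$-linear or of the form $z'=bz$ with $b$ in some $B_j$. After duplicating variables, we obtain blocks of auxiliary variables $z=(z_j)$, $\cD(B_j)$-subspaces $R_j$, and a $k$-subspace $Z$, such that
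\begin{equation}\label{eq:lin}
y\in W\iff\text{there is $z\in Z$ with $(y_j,z_j)\in R_j$ for all $j$}.
\end{equation}
This persists over every ring containing $\cD(N)$. Choose $\zeta\in Z$ over $\cX(N)$ with $(x_j,\zeta_j)\in R_j$. Let $R_j'\subset R_j$ be the $\cD(B_j)$-hull of $(x_j,\zeta_j)$, and put $R'=\bigoplus R_j'$.

Present $N$ as a star of groups, with leaves $B_j$ of type $1$ and a trivial central vertex of type $2$. Label $y_j$ and $z_j$ by the $j$th edge. Put $\xi=(x,\zeta)$. Let $Q_2$ be the projection onto $\{(y,z):z\in Z\}$, which is $2$-local.

There is a $1$-local projection $Q_1$ that fixes $\xi$ over $\cX(N)$ and whose range over $\cR(N)$ lies in $\{(y,z)\in R':y\in U\}$. For $\cX=\cR$, take the projection onto this subspace. For $\cX=\cQ$, let $a$ be the sum of the projections onto $(R')^\perp$ and $U^\perp\oplus0$. Then $a\xi$ is null, and $Q_1=\chi_{[0,\eps_s]}(a)$ works for small $s$.

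Now let $y\in\widehat W$, and choose $z$ with $(y,z)\in R'$. Each $z_j$ lies in the span of the $k$-hull of $\zeta_j$. Project the conclusion of Lemma~\ref{trivial} to the auxiliary coordinates. It gives $(y',z')\in R'$ over $\cR(N)$ with $y'\in U$ and $z-z'\in Z$. By \eqref{eq:lin}, $y-y'\in W$.
\end{proof}

\subsection{Invariant subspaces and small subspaces}

\begin{definition}\label{admissible}
A type-preserving action of $G$ on $T$ is \emph{admissible} if there is a subgroup $N\lhd G$ such that
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $G/N$ is residually torsion-free nilpotent;
\item $N$ is the free product of some abelian groups and the stabilizers $G_e$, $e\in E$, where $E$ is a set of representatives for the $N$-orbits of edges.
\end{enumerate}
\end{definition}

By the Kurosh subgroup theorem, (A1) and (A2) pass to every subgroup $H$, with $N\cap H$ in place of $N$. A type-preserving action with trivial edge stabilizers is admissible with $N=1$. In this subsection, $G$ is finitely generated and the action is admissible.

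For a subspace $U\subset\cR(G)^n$, let $U^-$ be the largest $\cD(G)$-subspace contained in $U$, and $U^+$ the smallest one containing it.

\begin{proposition}\label{rigid}
Let $U$ be an edge-local subspace.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The subspaces $U^-$ and $U^+$ are edge-rational.
\item If $U^-=0$ and $U^+=\cD(G)^n$, then every $\Pi\in M_n(\cD(G))$ with $\Pi U\subset U$ is edge-rational.
\end{enumerate}
\end{proposition}

\begin{proof}
Relabel so that the labels belong to $E$ and labels in the same $G$-orbit coincide. Write $U=\bigoplus U_e$.

(i) We can treat each block separately. After removing from $U_e$ its largest $\cD(G_e)$-subspace, we must show that it contains no nonzero vector over $\cD(G)$. If it does, multiply that vector on the right by a group element to make its leading coset $N$. By Lemma~\ref{lead}(i), its leading term $x$ lies in $U_e$. In Proposition~\ref{free} we then have $W=x\cD(N)\subset U_e$. So the $\cD(G_e)$-hull of $x$ lies in $U_e$, a contradiction. This treats $U^-$. Taking orthogonal complements treats $U^+$.

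(ii) Let $J\ne0$ be a matrix over $\cD(G)$ with $JU_{e'}\subset U_e$. Write its leading term as $J_0g$, where $J_0$ is over $\cD(N)$ and $g$ is chosen in its coset so that $e''=ge'\in E$. The subspace $U''=gU_{e'}$ is defined over $G_{e''}$. By Lemma~\ref{lead}(i), $J_0U''\subset U_e$.

Apply Proposition~\ref{free} to the matrix $x$ with components $(J_0U'',U'')$ and to the projection $U_e\oplus U''$. If $e''=e$, the two components form a single block. Since $U^+$ is the whole space, $W$ is the graph $\{(J_0c,c)\}$. Suppose that $(y,0)\in\widehat W$, with $y$ over $\cD(N)$. Then
\[
(y,0)=(J_0c,c)+(y',-c),\qquad y'\in U_e,\quad c\in U''.
\]
So $y\in U_e$, and $y=0$ because $U^-=0$. Therefore $\widehat W=W$.

If $e''\ne e$, the graph of $J_0$ is thus a direct sum of subspaces of the two components, which forces $J_0=0$. Hence $e''=e$. It follows that $e'=e$, that $g\in G_e$, and that $J_0$ is over $\cD(G_e)$. In particular, the leading coset of $J$ is $N$. If $J-J_0g$ were nonzero, the same argument would show that its leading coset is also $N$, which is absurd. So $J=J_0g$. Apply this to each block of $\Pi$.
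\end{proof}

\begin{proposition}\label{small}
Suppose that $N$ and the vertex stabilizers are tame. Let $P$ be an $i$-rational projection whose range contains no nonzero edge-rational subspace. Then $1-P$ is almost injective on every edge-local projection $U$ with $\lim\Tr U<1$.
\end{proposition}

\begin{proof}
We may treat one block of $P$ at a time. Thus all labels are edges at one vertex $v$, distinct labels lie in distinct $G$-orbits, and $J=1-P$ has entries in $\cD(G_v)$. By hypothesis, the columns of $J$ with a given label $e$ are right linearly independent over $\cD(G_e)$.

Since $G_e\le N$, the leading cosets define a finite filtration on the right $\cD(G_e)$-span of these columns. Replace the columns by a basis adapted to this filtration. Columns with the same label and the same leading coset now have linearly independent leading terms over $\cD(G_e)$. This change of basis and its inverse are moderate. By \eqref{eq:Phi}, it is enough to treat the new matrix and the correspondingly transformed projection, which has the same trace.

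For each leading coset that occurs, choose a representative $h\in G_v$. Multiply the columns with this leading coset on the right by $h^{-1}$, and change their labels from $e$ to $he$. All columns now have leading coset $N$. Two new labels lie in the same $N$-orbit only if the old labels and the old leading cosets agreed. Hence the columns of the leading term $J_0$ with labels in one $N$-orbit have the same label $f$, and they are independent over $\cD(G_f)$.

Let $x\le U$ be the spectral projection of $|J_0U|$ for $[0,\eps_s]$ within $U$. Then $J_0x=0$ over $\cQ(N)$. Move the labels into $E$ by elements of $N$, and apply Proposition~\ref{free} with $\cX=\cQ$. We obtain
\[
\dim\widehat W-\dim W\le\lim\Tr U<1 .
\]
Both dimensions are integers, so $\widehat W=W\subset\ker J_0$. The independence of the columns gives $\widehat W=0$. Hence $\Tr x$ is negligible. So $J_0$ is almost injective on $U$, and Lemma~\ref{lead}(ii) completes the proof.
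\end{proof}

\subsection{The combination theorem}

\begin{theorem}\label{comb}
If $G$ acts admissibly on a tree with tame vertex stabilizers, then $G$ is tame.
\end{theorem}

\begin{proof}
We may assume that $G$ is finitely generated. Suppose that it is not tame.

\medskip
\noindent\textbf{Step 1: a minimal system.}
A \emph{bad system} consists of a labelling and $i$-rational subspaces $W_i$ with projections $P_i$, such that $W_1\cap W_2=0$ over $\cD(G)$, while $\xi=P_1\xi=P_2\xi$ has a nonzero solution over $\cQ(G)$. This makes sense because $i$-rational matrices are moderate.

A bad system exists. Every element of $\cD(G)$ is an entry of the inverse of a matrix over $kG$ \cite{Cohn}. So some $A=\sum_gA_gg$ has an inverse that is not moderate. A spectral projection of $|A|$ then gives a nonzero solution of $Ax=0$ over $\cQ(G)$. Fix an edge $e_0$. For $g=1$ and each $g$ in the support of $A$, and for each edge $e$ on the path from $ge_0$ to $e_0$ inclusive, introduce a vector variable $z_{g,e}$ with label $e$. Impose
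\[
z_{g,ge_0}=gz_{1,e_0},\qquad z_{g,e}=z_{g,e'}\ \text{ for consecutive }e,e',\qquad \sum_gA_gz_{g,e_0}=0 .
\]
Each equation is $1$-local or $2$-local, and together they are equivalent to $Ax=0$. Let $W_i$ be the solution space of the $i$-local equations.

Choose a bad system with the least number $n$ of coordinates. Call a subspace $V$ \emph{tight} if $V=(V\cap W_1)\oplus(V\cap W_2)$. We record two consequences of minimality.
\begin{enumerate}[label=(\alph*)]
\item The only tight edge-rational subspaces are $0$ and the whole space.
\item Neither $W_i$ contains a nonzero edge-rational subspace.
\end{enumerate}
For (a), let $V$ be another such subspace. The images of $W_1$ and $W_2$ in the quotient by $V$ meet trivially. By minimality the image of $\xi$ vanishes. So $\xi$ solves the smaller system $(V\cap W_1,V\cap W_2)$, and $\xi=0$. For (b), such a subspace is tight, so it is the whole space. Then the other $W_i$ is zero, and again $\xi=0$.

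\medskip
\noindent\textbf{Step 2: restriction to the edges.}
By Lemma~\ref{approx}, there are $\gamma$ and a projection $p$ of non-negligible trace with $\|(1-P_i)p\|\le\eps_\gamma$. Put
\[
\sigma=\mathbb E(p),\qquad U_\lambda=\chi_{(\lambda,\infty)}(\sigma),\qquad u(\lambda)=\Tr U_\lambda .
\]
Suppose that $\eps_\gamma\le\lambda^2<1$, and write $U'=U_{\lambda^8}$. Let $Q_i\le U'$ be the spectral projection of $|(1-P_i)U'|$ for $[0,\lambda]$ within $U'$. It is $i$-local. We claim that
\begin{equation}\label{eq:key}
u(\lambda)\le\Tr Q_1+\Tr Q_2+145n\lambda .
\end{equation}

We have $\Tr((1-U')p)=\Tr((1-U')\sigma)\le n\lambda^8$. So there is $p'\le p$ with $\Tr(p-p')\le n\lambda^4$ and $\|(1-U')p'\|\le\lambda^2$. Then $\|(1-P_i)U'p'\|\le2\lambda^2$, which gives $\|(U'-Q_i)p'\|\le2\lambda$ and $\|(1-Q_i)p'\|\le3\lambda$. Apply Lemma~\ref{flow} to $p'$ and $q=U'-(Q_1\vee Q_2)$. It gives $\Tr(q\sigma)\le145n\lambda^2$, and hence $\Tr(qU_\lambda)\le145n\lambda$. Since $U_\lambda\le U'$, inequality \eqref{eq:key} follows.

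\medskip
\noindent\textbf{Step 3: reduction to $\rk\sigma=0$.}
Let $U$ be the range of $\sigma$ over $\cR(G)$. It is edge-local. Take $\lambda=\eps_s$ in \eqref{eq:key}. Over $\cR(G)$ we have $Q_i\subset W_i\cap U'$ and $U\subset U'$. As $s\to0$, both $\dim U'$ and $\lim u(\lambda)$ tend to $\dim U$. Hence
\[
\dim U\le\dim(U\cap W_1)+\dim(U\cap W_2),
\]
so $U$ is tight.

Choose $\Pi\in M_n(\cD(G))$ equal to the identity on $W_1$ and to zero on $W_2$. It preserves $U$, and therefore $U^-$ and $U^+$. These subspaces lie in $W_1+W_2$, so they are tight. They are edge-rational by Proposition~\ref{rigid}(i).

Suppose that $U$ is neither zero nor the whole space. By (a), $U^-=0$ and $U^+$ is the whole space. In particular, $W_1+W_2$ is the whole space. By Proposition~\ref{rigid}(ii), $W_1=\ran\Pi$ and $W_2=\ker\Pi$ are edge-rational. This contradicts (b).

Suppose that $U$ is the whole space. Then $W_1$ and $W_2$ are complementary, so $W_1^\perp\cap W_2^\perp=0$ and $\Tr P_1=\Tr(1-P_2)$. The map $(1-P_2)P_1$ has norm at most $4\eps_\gamma$ on the range of $P_1p$, which has dimension $\Tr p$. Passing to the adjoint gives $q\le1-P_2$ with $\Tr q\ge\Tr p$ and $\|P_1q\|\le4\eps_\gamma$. Thus $(W_1^\perp,W_2^\perp)$ is another minimal bad system, with solution $q$. By Lemma~\ref{flow}, $\mathbb E(q)\sigma$ is null. Since $\sigma$ is invertible over $\cR(G)$, we have $\rk\mathbb E(q)=0$.

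After passing to this second system if necessary, we may assume that $\rk\sigma=0$.

\medskip
\noindent\textbf{Step 4: trivial edge stabilizers.}
In this case $\sigma$ is a matrix of scalars, and $\rk\sigma=0$ means that $\|\sigma\|\le\eps_s$ for some $s$. Then $\Tr p=\Tr\sigma$ is negligible, a contradiction. This proves the theorem for actions with trivial edge stabilizers.

Returning to the general case, apply this to the free product decomposition (A2). Its factors are abelian or contained in vertex stabilizers. Hence $N$ is tame.

\medskip
\noindent\textbf{Step 5: choice of scale.}
Choose $s\le\gamma/2$ with $\lim u(\eps_{2s})<1$. Since $\sigma\le1$, we have $u(\eps_s)\ge\Tr p-n\eps_s\ge\Lambda^{-\kappa}$ for some $\kappa$. Put
\[
\lambda_j=\eps_s^{\,8^j},\qquad 0\le j\le l=\lfloor s\log_8\Lambda\rfloor .
\]
Then $\lambda_l\ge\eps_{2s}$, so the nondecreasing numbers $u(\lambda_j)$ lie in $[\Lambda^{-\kappa},1]$. For each term of our sequences, there is therefore $j<l$ such that $\lambda=\lambda_j$ satisfies
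\[
u(\lambda^8)\le\Lambda^{\kappa/l}u(\lambda)\le Cu(\lambda),\qquad C=8^{2\kappa/s}.
\]
By (b) and Proposition~\ref{small}, each $1-P_i$ is almost injective on $U_{\lambda^8}$. Take $\theta=1/(4C)$. Since $\lambda\le\eps_s$, we get $\Tr Q_i\le\frac14u(\lambda)+m$ with $m$ negligible. By \eqref{eq:key}, $u(\lambda)$ is negligible. This contradicts $u(\lambda)\ge\Lambda^{-\kappa}$.
\end{proof}

\section{Fuglede--Kadison determinants and L\"uck's problem}\label{s4}

\subsection{Admissible actions from Dehn filling}

Cubulated hyperbolic groups and fundamental groups of finite-volume hyperbolic 3-manifolds are virtually compact special. Their quasiconvex, respectively geometrically finite, subgroups are separable \cite{Agol,HW,Wise}. Special groups embed in right-angled Artin groups \cite{HW}, which are residually torsion-free nilpotent \cite{DK}.

We also use the following facts about Dehn filling. Let $G$ be virtually compact special and hyperbolic relative to $H_1,\dots,H_r$. There are finite-index normal subgroups $H_j'\lhd H_j$ whose normal closure $N$ in $G$ has the following properties.
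\begin{enumerate}[label=(F\arabic*)]
\item The group $G/N$ is virtually special.
\item For every $j$, we have $N\cap H_j=H_j'$.
\item The group $N$ is the free product of the conjugates $gH_j'g^{-1}$, where for each $j$ the element $g$ runs over a suitable transversal of $NH_j$ in $G$.
\end{enumerate}
Property (F1) is the malnormal special quotient theorem of Wise \cite{Wise,AGM}, in the relatively hyperbolic form of Einstein \cite{Einstein}. It holds whenever the $H_j'$ lie in certain fixed subgroups of finite index. Properties (F2) and (F3) hold whenever the $H_j'$ avoid a fixed finite set of nontrivial elements, by \cite{OsinFill} and \cite{Sun}. Residual finiteness lets us meet all these requirements at once.

\begin{proposition}\label{vtame}
Every group in Theorem~\ref{main1} has a residually torsion-free nilpotent tame subgroup of finite index.
\end{proposition}

\begin{proof}
We may assume that $G$ is compact special. We first show that, after passing to a subgroup of finite index, $G$ acts without inversions on trees $T_1,\dots,T_r$ with two properties. Each tree has one orbit of edges, whose stabilizer is malnormal and quasiconvex (convex cocompact in the cusped case). Every subgroup fixing a vertex in all the trees is abelian.

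Suppose that $G$ is hyperbolic; this includes the case of closed 3-manifolds. Hyperplane stabilizers in the universal cover of the special cube complex are quasiconvex and separable. Each of them is therefore malnormal in a subgroup of finite index \cite{HruskaWise}. Pass to a normal subgroup of finite index contained in these subgroups, taking one for each orbit of hyperplanes. Each orbit of hyperplanes under the new group is a disjoint family, and we take the dual trees. The combinatorial distance in the cube complex is the sum of the distances in these trees. So a subgroup fixing a vertex in each tree has a bounded orbit, and is trivial.

Suppose that $G$ is a nonuniform lattice in $\mathrm{PSL}_2(\C)$. By Cooper--Futer \cite{CF}, any two disjoint closed round discs in the sphere are separated by the limit set of a closed quasi-Fuchsian surface subgroup. Every complete geodesic meets the thick part of the manifold. By compactness, the limit sets of finitely many conjugacy classes of such subgroups separate every pair of distinct points. By separability, the compact convex core of each of these subgroups embeds in a finite cover. Pass to a normal subgroup of finite index contained in the groups of these covers. Each orbit of the convex hulls is now a locally finite family of separating sets at positive distance from each other. Their stabilizers are therefore malnormal, and we take the dual trees. If one of these hulls separates the two fixed points of a loxodromic element, that element fixes no vertex of the corresponding tree. So a subgroup fixing a vertex in every tree has no loxodromic elements, and is abelian.

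In both cases, discard any tree consisting of a single edge. Let $B$ be an edge stabilizer of $T_j$. The group $G$ is hyperbolic relative to $B$ together with the cusp subgroups, if there are any \cite{OsinElem}. Choose $N$ satisfying (F1)--(F3), and let $G_j$ be the preimage of a special subgroup of finite index in $G/N$. The conjugates of $B$ have finite images in $G/N$, while $G_j/N$ is torsion-free. Thus the edge stabilizers in $G_j$ are the conjugates of $N\cap B$. Now (F2) and (F3) give (A2), and (A1) holds because $G_j/N$ is special.

Let $G_*$ be the subgroup of $\bigcap_jG_j$ preserving types in all the trees. It acts admissibly on each of them. By Theorem~\ref{comb} and downward induction on $j$, every subgroup of $G_*$ that fixes a vertex in each of $T_1,\dots,T_j$ is tame. The induction starts with abelian groups at $j=r$ and ends with $G_*$ at $j=0$.
\end{proof}

\subsection{Small singular values and continuity}

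\begin{proof}[Proof of Theorem~\ref{main2}]
Restriction to a subgroup of finite index replaces $A$ by a larger matrix, depending linearly on $A$, and multiplies $\mu_{|A|}$ by the index. By Proposition~\ref{vtame}, we may assume that $G$ is residually torsion-free nilpotent and tame.

If the estimate fails, there are $A_\nu\in\mathcal K$ and $\Lambda_\nu\to\infty$ with
\[
\mu_{|A_\nu|}([0,e^{-\Lambda_\nu}])>\Lambda_\nu^{-\kappa}.
\]
Use this sequence $\Lambda$ in Section~\ref{s2}. The coefficients of $A=(A_\nu)$ are bounded. So there is a matrix $A'$ over $kG$ with $\|A-A'\|\le\eps_s$ for some $s\le1$. Then $\mu_{|A'|}([0,2\eps_s])$ is not negligible.

Along $\omega$, the matrices $A'_\nu$ converge in norm to an element of $\mathcal K$. The dimension of the kernel is upper semicontinuous and takes integer values, so $A'_\nu$ is injective on a set in $\omega$. Hence $A'$ is invertible over $\cD(G)$. Its inverse is moderate, so $\mu_{|A'|}([0,\eps_{s/2}))$ is negligible. Since $2\eps_s<\eps_{s/2}$, this is a contradiction.
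\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
For $\delta>0$, the function
\[
f_\delta(A)=\int\log\max\{x,\delta\}\,d\mu_{|A|}(x)
\]
is continuous, and it decreases to $\log\det A$ as $\delta\to0$. So $\det$ is upper semicontinuous, and hence continuous wherever it vanishes. This covers the non-injective matrices.

Kernel dimensions lie in a discrete set, by the Atiyah conjecture for a subgroup of finite index. So an injective matrix has a compact neighborhood $\mathcal K$ of injective matrices. By Theorem~\ref{main2} with $\kappa=2$,
\[
0\le f_\delta(A)-\log\det A=\int_0^\delta\mu_{|A|}([0,x])\,\frac{dx}{x}\le\frac{C}{|\log\delta|},\qquad A\in\mathcal K .
\]
Thus $\log\det$ is a uniform limit of continuous functions on $\mathcal K$.
\end{proof}

The \emph{Brown measure} of $A$ is $\frac1{2\pi n}\Delta_z\log\det(z-A)$. It plays the role of the eigenvalue distribution for a non-normal operator. In a general finite von Neumann algebra it is not norm continuous.

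\begin{corollary}
For $G$ as in Theorem~\ref{main1}, the Brown measure depends weakly continuously on $A\in M_n(\C[S])$.
\end{corollary}

\begin{proof}
If $A_\nu\to A$, the subharmonic functions $\log\det(z-A_\nu)$ are locally uniformly bounded above. By Theorem~\ref{main1}, they converge pointwise to $\log\det(z-A)$. By the compactness theorem for subharmonic functions, they converge in $L^1_{\mathrm{loc}}$. Hence their Laplacians converge.
\end{proof}

\subsection{Twisted $L^2$-torsion}

We use the following results of Duan \cite[Theorem~1.1 and Sections~3--4]{Duan}. For $M$ as in Theorem~\ref{main3}, the twisted $L^2$-chain complex is weakly acyclic and of determinant class for every $\rho$. The torsion is multiplicative under cutting along incompressible tori. For a Seifert piece with regular fibre $h$ and base orbifold of Euler characteristic $\chi$, it equals $\prod_j\min\{1,|\alpha_j|\}^{\chi}$, where the $\alpha_j$ are the eigenvalues of $\rho(h)$.

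\begin{proof}[Proof of Theorem~\ref{main3}]
Cut $M$ along incompressible tori into Seifert and hyperbolic pieces. The contribution of a Seifert piece is continuous by the formula above. On a hyperbolic piece $M'$, choose a finite CW structure. The twisted combinatorial Laplacians $\Delta_j(\rho)$ are injective matrices over $\C[\pi_1M']$. They have a fixed finite support, and their coefficients are continuous in $\rho$. The torsion of $M'$ is a product of fixed real powers of the numbers $\det\Delta_j(\rho)$ \cite[Chapter~3]{LueckBook}. These numbers are positive, and they are continuous by Theorem~\ref{main1}.
\end{proof}

\section{Concluding Remark}

The continuity question remains open in general, and two limits of our method suggest further problems. The first is malnormality. In Proposition~\ref{small}, it prevents a small subspace over one edge group from being carried to a small subspace over another. This fails for a product of two free groups, where the edge groups of either product splitting coincide. We expect the conclusion to survive.

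\begin{conjecture}
The Fuglede--Kadison determinant is continuous on $M_n(\C[S])$ for every right-angled Artin group, and hence for every virtually special group.
\end{conjecture}

The second is the rate of decay. Step~5 of the combination theorem compares about $\log\Lambda$ scales, and so gains an arbitrary power of $\Lambda=|\log\eps|$. It does not give a power of $\eps$. Such a bound would prove, for these groups, the positivity of Novikov--Shubin invariants conjectured by Lott and L\"uck \cite{LottLueck}. For an individual matrix over a free group it is a theorem of Sauer \cite{Sauer}.

\begin{question}
In Theorem~\ref{main2}, are there $C,c>0$ such that $\mu_{|A|}([0,\eps])\le C\eps^c$ for all $A\in\mathcal K$?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{Agol} I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning, \emph{Doc. Math.} 18 (2013).
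\bibitem{AGM} I.~Agol, D.~Groves and J.~F.~Manning, An alternate proof of Wise's malnormal special quotient theorem, \emph{Forum Math. Pi} 4 (2016).
\bibitem{BR} L.~B\'enard and J.~Raimbault, Twisted $L^2$-torsion on the character variety, \emph{Publ. Mat.} 66 (2022).
\bibitem{Boyd} D.~W.~Boyd, Uniform approximation to Mahler's measure in several variables, \emph{Canad. Math. Bull.} 41 (1998).
\bibitem{CS} I.~Charlesworth and D.~Shlyakhtenko, Free entropy dimension and regularity of non-commutative polynomials, \emph{J. Funct. Anal.} 271 (2016).
\bibitem{Cohn} P.~M.~Cohn, \emph{Skew Fields}, Cambridge University Press, 1995.
\bibitem{CF} D.~Cooper and D.~Futer, Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds, \emph{Geom. Topol.} 23 (2019).
\bibitem{Duan} J.~Duan, On the positivity of twisted $L^2$-torsion for 3-manifolds, arXiv:2209.10145.
\bibitem{DFL} J.~Dubois, S.~Friedl and W.~L\"uck, The $L^2$-Alexander torsion of 3-manifolds, arXiv:1410.6918.
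\bibitem{DK} G.~Duchamp and D.~Krob, The lower central series of the free partially commutative group, \emph{Semigroup Forum} 45 (1992).
\bibitem{Einstein} E.~Einstein, Hierarchies for relatively hyperbolic virtually special groups, arXiv:1903.12284.
\bibitem{FackKosaki} T.~Fack and H.~Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} 123 (1986).
\bibitem{FK} B.~Fuglede and R.~V.~Kadison, Determinant theory in finite factors, \emph{Ann. of Math.} 55 (1952).
\bibitem{HW} F.~Haglund and D.~T.~Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008).
\bibitem{HruskaWise} G.~C.~Hruska and D.~T.~Wise, Packing subgroups in relatively hyperbolic groups, \emph{Geom. Topol.} 13 (2009).
\bibitem{Hughes} I.~Hughes, Division rings of fractions for group rings, \emph{Comm. Pure Appl. Math.} 23 (1970).
\bibitem{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, The strong Atiyah and L\"uck approximation conjectures for one-relator groups, \emph{Math. Ann.} 376 (2020).
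\bibitem{Kammeyer} H.~Kammeyer, A counterexample to the determinant approximation conjecture, arXiv:2609.15567.
\bibitem{KV} M.~Kotowski and B.~Vir\'ag, Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups, \emph{Comm. Math. Phys.} 352 (2017).
\bibitem{LiThom} H.~Li and A.~Thom, Entropy, determinants, and $L^2$-torsion, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{Linnell} P.~A.~Linnell, Division rings and group von Neumann algebras, \emph{Forum Math.} 5 (1993).
\bibitem{Liu} Y.~Liu, Degree of $L^2$-Alexander torsion for 3-manifolds, \emph{Invent. Math.} 207 (2017).
\bibitem{LottLueck} J.~Lott and W.~L\"uck, $L^2$-topological invariants of 3-manifolds, \emph{Invent. Math.} 120 (1995).
\bibitem{LueckBook} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem{LueckTwist} W.~L\"uck, Twisting $L^2$-invariants with finite-dimensional representations, arXiv:1510.00057.
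\bibitem{LueckSurvey} W.~L\"uck, Survey on $L^2$-invariants and 3-manifolds, arXiv:2102.04549.
\bibitem{MS} T.~Mai and R.~Speicher, Fuglede--Kadison determinants of matrix-valued semicircular elements, preprint, 2024.
\bibitem{MSY} T.~Mai, R.~Speicher and S.~Yin, The free field: realization via unbounded operators and Atiyah property, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{OsinElem} D.~V.~Osin, Elementary subgroups of relatively hyperbolic groups and bounded generation, \emph{Internat. J. Algebra Comput.} 16 (2006).
\bibitem{OsinFill} D.~V.~Osin, Peripheral fillings of relatively hyperbolic groups, \emph{Invent. Math.} 167 (2007).
\bibitem{Sauer} R.~Sauer, Power series over the group ring of a free group and applications to Novikov--Shubin invariants, in \emph{High-Dimensional Manifold Topology}, World Scientific, 2003.
\bibitem{Sun} B.~Sun, Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems, \emph{J. Algebra} 542 (2020).
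\bibitem{WWY} P.~Wang, X.~Wang and R.~Yang, Spectral dynamics and Fuglede--Kadison determinants for wreath products, arXiv:2611.03711.
\bibitem{Wise} D.~T.~Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
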